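\documentclass[12pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{para}[subsection]{}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Gmlog}{\mathbb G_{m,\log}}
\newcommand{\Gb}{\overline{\mathbb G}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\cExt}{\mathcal Ext}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\Stk}{\mathrm{Stk}}
\newcommand{\sig}{\sigma}
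\newcommand{\Sig}{\Sigma}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Duals of weak log abelian varieties\\ and the Fourier--Mukai transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every weak log abelian variety $A$ over an fs log scheme has a dual weak log abelian variety $A^*$, and $A^{**}=A$. No polarization is needed, not even on the fibers. Moreover, the Poincar\'e bundle identifies the quasi-coherent derived category of $A$ with that of the semiabelian part of $A^*$.
\end{abstract}

\section*{Contents}

\noindent\S\ref{s:cone}. Cones attached to an admissible pairing

\noindent\S\ref{s:model}. The underlying stack and derived models

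\noindent\S\ref{s:line}. Line bundles on weak log abelian varieties

\noindent\S\ref{s:G}. $\cExt(A,\Gm)$ is semiabelian

\noindent\S\ref{s:dual}. The dual and the double dual

\noindent\S\ref{s:FM}. $D(A)=D(G^*)$

\section*{Introduction}

Kajiwara, Kato and Nakayama attach to a weak log abelian variety $A$ a subsheaf $A^*$ of $\cExt(A,\Gmlog)$, its dual. In \cite{KKNd} they show that $A^*$ is a log abelian variety with $A^{**}=A$, provided that $A$ is a log abelian variety having a polarization \'etale locally. The case of constant degeneration goes back to \cite{KKN2}. The method of \cite{KKNd} is to divide $A$ by the kernel of a polarization. But a weak log abelian variety, like a complex torus, need not be polarizable even on a fiber, and it may have no nonzero homomorphism to its dual (Remark \ref{r:hom}).

Here we establish the duality wherever $A^*$ is defined, and we carry it over to derived categories. For any weak log abelian variety $A$ over any fs log scheme, we prove the following.

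\smallskip
(1) {\it $A^*$ is a weak log abelian variety with semiabelian part $G^*=\cExt(A,\Gm)$, and $A^{**}=A$} (Theorem \ref{main}).

(2) {\it The Poincar\'e bundle on $A\times G^*$ gives an equivalence $D(G^*)\simeq D(A)$ of unbounded quasi-coherent derived categories} (Theorem \ref{FM}).
\smallskip

For abelian varieties, (2) is the theorem of Mukai \cite{Mu}. Over a log point it reduces to a transform for $1$-motives of the kind studied by Laumon \cite{La}. For degenerating families, the closest result is that of Arinkin and Fedorov \cite{AF}, who construct a fully faithful transform from $\Pic^\tau$ of certain flat proper degenerations of abelian varieties to these degenerations; see also \cite{BMP} for torus rank one. In (2) the target is $A$ itself rather than a model, and the transform is an equivalence.

The difficulty is that $A$ is not representable and that its proper models need not be flat. The covering of $A$ by proper models in \cite{KKN5} and the GAGF for torsors in \cite{KKN6} require an additional hypothesis (\cite{KKN5} 1.4.1), so we cannot use them. We observe instead that the toric charts of $A$, although not flat, form a tower which is interleaved with free modules. It follows that $A$ has an underlying stack compatible with derived base change. This lets us compare $A$ with a derived enhancement of any proper model.

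Section \ref{s:cone} contains the combinatorics and the results quoted from the theory of log abelian varieties. In Section \ref{s:model} we construct the derived models. From them we deduce, in Section \ref{s:line}, finiteness and algebraization theorems for line bundles. Section \ref{s:G} constructs $G^*$. We prove (1) in Section \ref{s:dual} and (2) in Section \ref{s:FM}.

\section{Cones attached to an admissible pairing}\label{s:cone}

Sheaves on fs log schemes are taken for the strict \'etale topology. We put $\Gb=\Gmlog/\Gm$.

\begin{para}\label{adm}
Let $\cS$ be a sharp fs monoid, written additively. Put $\sig=\Hom(\cS,\R_{\ge0})$, and let $N_1,\dots,N_n\in\Hom(\cS,\N)$ be the primitive generators of its edges. Let $\langle\ ,\ \rangle\colon X\times Y\to\cS^{\gp}$ be a pairing of finitely generated free abelian groups, and write $N(x,y)=N(\langle x,y\rangle)$ for $N\in\sig$. For a face $\phi$ of $\sig$, let $X_\phi\subset X$ and $Y_\phi\subset Y$ be the common kernels of the forms $N\in\phi$.

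We assume that the pairing is {\it admissible} (\cite{KKN2} 7.1): if $\phi'$ is the face generated by a face $\phi$ and an element $N\in\sig$, then $N$ is a perfect pairing on $(X_\phi/X_{\phi'})_\R\times(Y_\phi/Y_{\phi'})_\R$. In particular, if $N$ alone generates the face $\phi'$, its kernels are $X_{\phi',\R}$ and $Y_{\phi',\R}$.
\end{para}

\begin{para}
Let $C=\{(N,N(\cdot,y))\mid N\in\sig,\ y\in Y_\R\}\subset\sig\times\Hom(X,\R)$. A {\it cone} will mean a rational polyhedral cone contained in $C$. The group $Y$ acts on $C$ by $(N,l)+y=(N,l+N(\cdot,y))$.

Fix finitely many generators $y_j$ of $Y$. Put $\Box=\sum_j[-1,1]y_j$ and $\|x\|_i=\sum_j|N_i(x,y_j)|$. For $m\ge1$, let $\sig_m$ be generated by the $(N_i,N_i(\cdot,y))$ with $y\in m\Box$. It lies in $C$ by admissibility, and every cone lies in some $\sig_m$. Its dual monoid is
$$\sig_m^\vee=\{(\mu,x)\in\cS^{\gp}\times X\mid N_i(\mu)\ge m\|x\|_i\text{ for all }i\}.$$
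\end{para}

The next lemma is our substitute for flatness.

\begin{lem}\label{lambda}
There are an integer $c\ge1$ and elements $\lambda_x\in\cS$ $(x\in X)$ such that $\|x\|_i\le N_i(\lambda_x)\le c\|x\|_i$ for all $x$ and $i$.
\end{lem}

\begin{proof}
Suppose that $N_i$ lies in the face generated by the $N_j$ $(j\in J)$. By admissibility, the seminorm $\|\cdot\|_i$ on $X_\R$ vanishes wherever all the $\|\cdot\|_j$ $(j\in J)$ do. So there is an integer $c_0\ge1$ with $\|x\|_i\le c_0\max_{j\in J}\|x\|_j$ for all such $i,J$ and all $x$.

For each face $\phi\ne\sig$, choose $p_\phi\in\cS$ whose zero locus in $\sig$ is $\phi$. Put
$$d_\phi(x)=\min_{N_j\notin\phi}\|x\|_j,\qquad \lambda_x=c_0\sum_{\phi\neq\sig} d_\phi(x)p_\phi.$$
If $N_i(p_\phi)\ne0$, then $d_\phi(x)\le\|x\|_i$. This gives the upper bound. For the lower bound, assume $\|x\|_i>0$, and let $\phi$ be generated by the $N_j$ with $c_0\|x\|_j<\|x\|_i$. Then $N_i\notin\phi$ by the choice of $c_0$. Hence $N_i(\lambda_x)\ge c_0d_\phi(x)\ge\|x\|_i$.
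\end{proof}

The following finiteness is implicit in the theory of models (cf.\ the proof of \cite{KKN6} Theorem 2.7). We include a proof.

\begin{lem}\label{finite}
For cones $\tau$ and $\tau'$, the set $\{(\tau+y)\cap\tau'\mid y\in Y\}$ is finite.
\end{lem}

\begin{proof}
We claim that there is $c'$ such that $t_iN_i(\cdot,\Box)\subset N(\cdot,c'\Box)$ whenever $N=\sum t_iN_i$ with $t_i\ge0$. Otherwise, take a sequence of $(t_i)_i$ along which the best constant tends to infinity. After passing to a subsequence, the indices with $t_i\neq0$ fall into classes $I_1,\dots,I_r$, and there are positive sequences $\epsilon_a$ such that $\epsilon_{a+1}/\epsilon_a\to0$ and $t_i/\epsilon_a$ has a positive limit for $i\in I_a$. Let $\phi_a$ be generated by the $N_i$ with $i\in I_1\cup\dots\cup I_a$. Write the forms as square matrices on $X/X_{\phi_r}\times Y/Y_{\phi_r}$, in bases adapted to the flags $(X_{\phi_a})$ and $(Y_{\phi_a})$. Let $\Delta$ be the diagonal matrix which divides the rows belonging to $X_{\phi_{a-1}}/X_{\phi_a}$ by $\epsilon_a$. Then $\Delta t_iN_i$ is bounded, and $\Delta N$ converges to a block triangular matrix, whose diagonal blocks are invertible by admissibility. So $N^{-1}t_iN_i$ is bounded, a contradiction.

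Take $m$ with $\tau,\tau'\subset\sig_m$. Let $\phi$ be the face of $\sig$ generated by the image of $(\tau+y)\cap\tau'$, and choose $N$ in this image which generates $\phi$. By the claim, $N(\cdot,y)\in N(\cdot,2nmc'\Box)$. So the class of $y$ in $Y/Y_\phi$ belongs to a finite set. The intersection depends only on $\phi$ and on this class.
\end{proof}

\begin{para}\label{fan}
A {\it complete fan} is a $Y$-stable fan with support $C$ and with finitely many $Y$-orbits of cones. One exists by \cite{KKN1} Theorem 5.2.1. The stabilizer of a cone fixes it pointwise, and after barycentric subdivision no two faces of a cone are in the same orbit. So the star subdivisions of toric resolution can be performed orbit by orbit. We fix a complete fan $\Sig$ all of whose cones are regular. By Lemma \ref{finite}, it cuts out a finite subdivision $\Sig_m$ of $\sig_m$.

Put $\Lambda=\Z[\cS]$, $\Lambda_m=\Z[\sig_m^\vee]$ and $T=\cHom(X,\Gm)$. Let $\bS=\Spec\Lambda$ with its usual log structure. The toric log scheme $Z^\tau$ of a cone or a fan $\tau$ is a subsheaf of $\cHom(X,\Gmlog)$ over $\bS$. We put
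$$Z=\bigcup_mZ^{\sig_m},\qquad Q=Z/T=\cHom(X,\Gb)^{(Y)},\qquad E=Q/\bar Y,$$
and $Q^\tau=Z^\tau/T$, $E^\Sig=Q^\Sig/\bar Y$. Here $\bar Y$ is the image of $Y$ in $Q$. It is represented by a strict \'etale group space. The transposed pairing gives $\bar X\subset Q^*=\cHom(Y,\Gb)^{(X)}$. Base change is indicated by a subscript, which we omit in Section \ref{s:dual}.
\end{para}

\begin{para}\label{weak}
A {\it weak log abelian variety} over an fs log scheme $S$ (\cite{KKN4} 1.6) is an abelian sheaf $A$ on $(\mathrm{fs}/S)$ with the following properties.

(W1) Each geometric fiber is $G_{\log}^{(Y)}/Y$ for an admissible nondegenerate log $1$-motif $[Y\to G_{\log}]$.

(W2) \'Etale locally on $S$, there are a chart $S\to\bS$, a pairing as in \ref{adm}, and an exact sequence $0\to G\to A\to E_S\to0$ with $G$ a semiabelian scheme.

(W3) The diagonal of $A$ is represented by finite morphisms.

We speak of the {\it standard situation} if $S=\Spec R$ is affine, the data in (W2) are given on $S$, and $G$ has constant relative dimension $g$. We then put $\tilde A=A\times_EQ$. We use the following results.

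(a) Locally on $S$, $A$ comes by a strict base change from a base of finite type over $\Z$ (\cite{KKN4} Proposition 9.2, \cite{KKN6} Remark 2.9).

(b) The model $A\times_EE^\Sig$ is a proper algebraic space over $S$ with an fs log structure (\cite{KKN4} Theorems 8.1 and 17.1).

(c) Given (W1) and (W2), the condition (W3) holds if the zero section is represented by proper morphisms (\cite{KKN6} Lemma 2.8).

(d) Let $A=G^{(Y)}_{\log}/Y$ have constant degeneration, and let $[X\to G^*_{\log}]$ be the dual log $1$-motif. Then $\cExt(A,\Gm)=G^*$ and $\cExt(A,\Gmlog)=G^*_{\log}/X$. The subsheaf $A^*=(G^*_{\log})^{(X)}/X$ is a weak log abelian variety, and a log abelian variety if $A$ is one. It is functorial in $A$, and $A^{**}=A$ (\cite{KKN2} Section 2 and Theorem 7.4, \cite{KKN5} 1.2).

For a general $A$, a section of $\cExt(A,\Gmlog)$ belongs by definition to the {\it dual} $A^*$ if, at every fs log point, it belongs to the dual in (d) (\cite{KKNd} 3.1).
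\end{para}

\section{The underlying stack and derived models}\label{s:model}

\begin{para}\label{stk}
A derived ring means an animated commutative ring. It is {\it truncated} if $\pi_i=0$ for $i\gg0$. Let $\Stk$ be the $\infty$-category of \'etale sheaves of spaces on truncated derived rings. For $\cF\in\Stk$, put
$$D(\cF)=\varprojlim_{\Spec R'\to\cF}D(R').$$
Define $D^{\le a}(\cF)$ in the same way, and let $D^-(\cF)$ consist of the objects which lie in some $D^{\le a}$ locally on the base. A derived algebraic stack defines an object of $\Stk$, the colimit of its truncations. By nilcompleteness (cf.\ \cite{SAG} 19.2.1.5), this passage does not change $D^-$, line bundles, or torsors under smooth groups.

The functor which forgets the log structure of an fs log scheme respects \'etale covers. So it extends to a colimit-preserving functor $F\mapsto F^\circ$ from sheaves of spaces on fs log schemes to $\Stk$. We call $F^\circ$ the {\it underlying stack} of $F$. Line bundles, $\Gm$-gerbes and their sections are the same on $F$ and on $F^\circ$. We put
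$$D(F):=D(F^\circ)=\varprojlim_{U\to F}D_{\mathrm{qc}}(U),$$
where $U$ ranges over affine fs log schemes. Three properties will be used.

(i) If $F$ is represented by an algebraic stack with an fs log structure, then $F^\circ$ is this stack. This is seen from a smooth presentation. For example, $(Q^\tau)^\circ=[Z^\tau/T]$.

(ii) If $F'\to F$ is a torsor under a strict smooth group space, so is $F'^\circ\to F^\circ$. This is clear for representable $F$, and colimits are universal.

(iii) A map from a tower of derived rings to a tower of ordinary rings, which is a pro-isomorphism on each $\pi_i$, induces an equivalence on $\varinjlim\Spec$, already as presheaves on truncated rings. Indeed, on $\pi_0$ it is a pro-isomorphism of rings, and each further Postnikov stage of the source is a square-zero extension by a pro-zero module.
\end{para}

\begin{prop}\label{bc}
For every fs log scheme $S'$ over $\bS$, we have $(E_{S'})^\circ=E^\circ\times_{\bS^\circ}S'^\circ$. For a weak log abelian variety $A$ over $S$ and every morphism $S'\to S$, we have $(A_{S'})^\circ=A^\circ\times_{S^\circ}S'^\circ$.
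\end{prop}

Note that the base changes on the left are saturated, whereas those on the right are derived.

\begin{proof}
Apply (ii) to the torsors $Z\to Q$, $Q\to E$ and $A\to E_S$. This reduces both assertions to $(Z_{S'})^\circ=Z^\circ\times_{\bS^\circ}S'^\circ$. We may assume that $S'=\Spec R'$ has an fs chart $\cS'$ with a compatible homomorphism $\cS\to\cS'$. Let $\cS'_m\subset\cS'^{\gp}\times X$ be the saturation of the submonoid generated by $\cS'$ and $\sig_m^\vee$. Then $Z^{\sig_m}_{S'}$ is the spectrum of $R'_m=R'\otimes_{\Z[\cS']}\Z[\cS'_m]$. For the parts of degree $x\in X$, Lemma \ref{lambda} gives
$$(\sig_{cm}^\vee)_x\subset m\lambda_x+\cS\subset(\sig_m^\vee)_x,\qquad
(\cS'_{cm})_x\subset m\lambda_x+\cS'\subset(\cS'_m)_x.$$
To check the third inclusion, write $k(p,x)=(p',0)+(\mu,kx)$ with $k\ge1$, $p'\in\cS'$ and $(\mu,kx)\in\sig_{cm}^\vee$. Then $\mu-km\lambda_x\in\cS$, so that $k(p-m\lambda_x)\in\cS'$, and $\cS'$ is saturated.

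Hence the maps $R'\otimes^L_\Lambda\Lambda_{cm}\to R'\otimes^L_\Lambda\Lambda_m$ and $R'_{cm}\to R'_m$ factor, compatibly, through the same free $R'$-module, with basis $(m\lambda_x,x)_{x\in X}$. So $R'\otimes_\Lambda^L\Lambda_m\to R'_m$ is a pro-isomorphism on homotopy groups, and (iii) applies.
\end{proof}

In the rest of this section we are in the standard situation, and $R_m=R\otimes_\Lambda\Lambda_m$.

\begin{lem}\label{nil}
Assume that the nonzero elements of $\cS$ are nilpotent in $R$, and replace $X,Y$ by $X/X_\sig,Y/Y_\sig$. Then $A$ has constant degeneration and $A^\circ=[B/Y]$, where $B$ is the abelian part of $G$ and $Y$ acts by translations.
\end{lem}

\begin{proof}
By \cite{KKN2} Theorem 7.3 (1), the extension $\tilde A$ of $Q_S$ by $G$ is the pushout of $Z_S$ along a homomorphism $T\to G$. By (W1), this identifies $T$ with the torus part of $G$. So $\tilde A=(G\times Z_S)/T=G_{\log}^{(Y)}$. Since $\lambda_x\ne0$ for $x\ne0$, the above inclusions show that $R_{c(m+k)}\to R_m$ vanishes in all nonzero degrees for large $k$. Thus $(Z_S)^\circ=\Spec R$ and $\tilde A^\circ=G/T=B$.
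\end{proof}

After a change of chart, the lemma applies over an artinian local ring, and over a dense open subset of an integral base.

\begin{para}
We define the {\it derived model} of $A$ as
$$\pi\colon\cP=A^\circ\times_{E^\circ}(E^\Sig)^\circ\longrightarrow A^\circ.$$
By Proposition \ref{bc}, $\cP$ is a $G$-torsor over the derived base change to $R$ of the algebraic stack $(E^\Sig)^\circ$, which is locally of finite type over $\Lambda$. Its classical truncation underlies the model in \ref{weak} (b). Hence $\cP$ is a derived algebraic space, proper and almost of finite presentation over $R$. Its formation commutes with strict base change.

Put $\tilde\cP=\cP\times_{A^\circ}\tilde A^\circ$. Then $\tilde\cP\to\tilde A^\circ$ is the colimit over $m$ of the morphisms
$$f_m\colon\cX'_m=\tilde A^\circ\times_{Q^\circ}(Q^{\Sig_m})^\circ\longrightarrow\cX_m=\tilde A^\circ\times_{Q^\circ}(Q^{\sig_m})^\circ.$$
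Here $\cX_m$ is a $G$-torsor over $[\Spec(R\otimes^L_\Lambda\Lambda_m)/T]$, and $f_m$ is a derived base change of the toric modification $[Z^{\Sig_m}/T]\to[Z^{\sig_m}/T]$. So $f_m$ is proper, and $f_{m*}\cO=\cO$ by toric vanishing. (Direct images of complexes are always derived.)
\end{para}

\begin{prop}\label{ff}
The functor $\pi^*\colon D^-(A)\to D^-(\cP)$ is fully faithful. A line bundle on $\cP$ comes from $A$ if and only if, for every $m$, its pullback to $\cX'_m$ comes from a line bundle on $\cX_m$.
\end{prop}

\begin{proof}
By the projection formula, $f_m^*$ is fully faithful, and it stays so after an \'etale base change on $S$. Take the limit over $m$. We find that pullback along $\tilde\cP\times\bar Y^k\to\tilde A^\circ\times\bar Y^k$ is fully faithful on $D^{\le0}$ for all $k\ge0$. These are the terms of the \v Cech nerves of $\tilde\cP\to\cP$ and $\tilde A^\circ\to A^\circ$. Both assertions follow by descent.
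\end{proof}

\section{Line bundles on weak log abelian varieties}\label{s:line}

We stay in the standard situation and assume that $R$ is noetherian. An $R$-algebra is given the inverse image log structure.

\begin{prop}\label{perfect}
For a line bundle $L$ on $A$, the complex $R\Gamma(A,L)$ is perfect of Tor-amplitude in $[0,g]$, and its formation commutes with every base change $R\to R'$. We have $H^0(A_{R'},\cO)=R'$.
\end{prop}

\begin{proof}
By Proposition \ref{ff}, the complex is $R\Gamma(\cP,\pi^*L)$. So it commutes with base change, and it is pseudo-coherent by the direct image theorem for proper morphisms (\cite{SAG} 5.6.0.2). By Lemma \ref{nil}, its fibers are of the form $R\Gamma(Y,R\Gamma(B,L))$. They lie in degrees $[0,g]$, which gives the first assertion. The zero section splits $R$ off $R\Gamma(A,\cO)$, and the fibers of the complement lie in degrees $\ge1$.
\end{proof}

\begin{para}
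Let $\beta$ be a $\Gm$-gerbe on $A$ whose pullbacks to $\tilde A$ and to $\cP$ are trivial. A section of $\beta$ will be called a {\it twisted line bundle}. On $\tilde A$, on $\cP$ and on stacks over them, a trivialization of $\beta$ turns it into a line bundle. So Proposition \ref{ff} and its proof apply to twisted line bundles. Let $\Pic_\beta(R')$ be the groupoid of twisted line bundles on $A_{R'}$.
\end{para}

\begin{lem}\label{open}
Let $L$ be a twisted line bundle on $\cP$. Call $s\in S$ {\rm good} if the restriction of $L$ to the derived fiber $\cP_s$ comes from $A_s$. Then the good points form an open subset, over which $L$ comes from $A$.
\end{lem}

\begin{proof}
Let $U_m$ be the set of points of $\cX_m$ over which $L$ is trivial on the derived geometric fiber of $f_m$. Let $u\in U_m$, and work on an affine smooth chart. The complex $f_{m*}L$ is almost perfect, and its fiber at $u$ is one-dimensional and in degree $0$. So its localization at $u$ is free of rank one. A generator extends to a section of $L$ over a neighborhood of $u$, and this section has no zero on $f_m^{-1}(u)$. As $f_m$ is proper, it trivializes $L$ over a smaller neighborhood. Thus $U_m$ is open and $L$ descends over $U_m$.

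Next, $U_m$ is $G$-stable. Indeed, over a geometric point $t$ of $\cX_m/G$, the morphism $f_m$ is a projection $G_t\times F\to G_t$. By the argument just given, the relation $L|_{\{a\}\times F}\cong L|_{\{a'\}\times F}$ is open on $G_t\times G_t$. Since $G_t$ is connected, this equivalence relation has only one class.

So the complement of $U_m$ corresponds to a $T$-stable closed subset of $\Spec R_m$. Its image $S_m$ in $S$ is closed, because the part of degree $0$ of $R_m$ is $R$. By Proposition \ref{ff}, the set of good points is the complement of $\bigcup_mS_m$, and $L$ comes from $A$ over any open subset of it. In particular, this set is stable under generization.

It remains to show that, if $s$ is good, so is a dense open subset of $\bar{\{s\}}$. By Lemma \ref{nil}, we may assume that $S$ is integral with generic point $s$ and that $A^\circ=[B/Y]$. A twisted line bundle on $[B/Y]$ consists of a line bundle on $B$ and finitely many isomorphisms subject to finitely many relations. Hence the one given over $s$ spreads out. So does its isomorphism with $L$ on $\cP_s$, since $\cP$ is quasi-compact and separated.
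\end{proof}

\begin{prop}\label{GAGF}
$(1)$ $\Pic_\beta$ commutes with filtered colimits of $R$-algebras.

$(2)$ For a complete noetherian local $R$-algebra $(R',\mathfrak m)$, we have $\Pic_\beta(R')\simeq\varprojlim_k\Pic_\beta(R'/\mathfrak m^k)$.
\end{prop}

\begin{proof}
Both statements hold for line bundles on $\cP$; the second is the derived Grothendieck existence theorem (\cite{SAG} 8.5.0.3). By Proposition \ref{ff}, only essential surjectivity is in question. In (1), we may assume that $R'=\varinjlim R'_i$ with $R'_i$ of finite type over $R$. An object of $\Pic_\beta(R')$ gives a twisted line bundle on some $\cP_{R'_i}$. Its good locus is open and contains the image of $\Spec R'$, hence that of $\Spec R'_j$ for large $j$. In (2), a formal object gives a twisted line bundle on $\cP_{R'}$ for which the closed point is good. In both cases Lemma \ref{open} concludes.
\end{proof}

\section{$\cExt(A,\Gm)$ is semiabelian}\label{s:G}

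Let $A$ be a weak log abelian variety over $S$, and put $G^*=\cExt(A,\Gm)$. By a {\it semiabelian space} we mean a smooth separated commutative group algebraic space of finite presentation with semiabelian fibers.

\begin{prop}\label{space}
$G^*$ is represented by a semiabelian space, strict over $S$.
\end{prop}

\begin{proof}
By \ref{weak} (a), we may assume that we are in the standard situation, with $R$ of finite type over $\Z$. Let $\mu$ be the addition of $A$. For a line bundle $L$ on $A$, put $\partial L=\mu^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$. By Proposition \ref{perfect}, functions on $A$, $A^2$ and $A^3$ come from the base. Hence $G^*(U)$ is the group of line bundles $L$ on $A_U$, rigidified along the zero section, for which $\partial L$ is trivial. By Proposition \ref{bc}, it depends only on the underlying $R$-scheme of $U$.

We use Artin's criterion (\cite{St} Tag 07Y1). It says that an \'etale sheaf on $R$-schemes is an algebraic space if it is limit preserving, satisfies the Rim--Schlessinger condition with finite-dimensional tangent spaces, has effective formal objects and a representable diagonal, and satisfies openness of versality.

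Limit preservation and effectivity follow from Proposition \ref{GAGF} for $A$ and $A^2$. Over an artinian local ring, $G^*$ is a semiabelian scheme of dimension $g$, by Lemma \ref{nil} and \ref{weak} (d). This gives the infinitesimal conditions.

By Proposition \ref{perfect}, the functor $R'\mapsto H^0(A_{R'},L)$ is the kernel of a map of vector bundles, and so it is an affine scheme of finite type. The locus where a rigidified $L$ is trivial is the scheme of pairs $(t,t')$ of sections of $L$ and $L^{-1}$ with $t(0)=t'(0)=1$, since then $tt'=1$. So the diagonal is representable.

Let $U\to G^*$ with $U$ of finite type over $R$, and let $\Omega$ be the conormal sheaf of $U\to U\times_{G^*}U$. By the description over artinian rings, $U\to G^*$ is versal at $u$ if and only if $U$ is smooth over $R$ at $u$, say of relative dimension $d$, and $\dim\Omega\otimes k(u)\le d-g$. This condition is open.

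Thus $G^*$ is a smooth group algebraic space with semiabelian fibers. It is quasi-compact, since $U+U=G^*$ for any open neighborhood $U$ of the zero section. For separatedness, let $V$ be a discrete valuation ring and let $L\in G^*(V)$ be trivial on the generic fiber. By Proposition \ref{perfect}, $H^0(A_V,L)$ is free of rank one, and a generator $t$ is nonzero on the closed fiber. There $t$ is a section of an algebraically trivial line bundle on the abelian variety $B$, so it has no zero. Hence $t(0)$ is a unit. The same holds for $L^{-1}$, and $L$ is trivial.
\end{proof}

The condition (W2) asks for a scheme. As in Raynaud's theorem on abelian algebraic spaces (\cite{FC} I.1.9), we pass to a normal base. The next lemma and its proof are adapted from the case of schemes, \cite{FC} I.2.7. A semiabelian space over a trait is a scheme (\cite{An} Th\'eor\`eme 4.B), so that this case applies over traits.

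\begin{lem}\label{extend}
Let $H,H'$ be semiabelian spaces over a normal integral noetherian scheme $S$ with generic point $\eta$. Then every homomorphism $h\colon H_\eta\to H'_\eta$ extends over $S$. If $H$ is a torus and $h$ is a closed immersion, so is the extension.
\end{lem}

\begin{proof}
Let $\Gamma\subset H\times_SH'$ be the closure of the graph. Over any trait $V$ dominating $S$, $h$ extends to some $h_V$. So $\Gamma\to H$ is proper, by the valuative criterion.

To see that it is quasi-finite over $s\in S$, we may assume that $S$ is strictly local with closed point $s$. Every point of $\Gamma_s$ lies on the graph of $h_V$ for some $V$ centered at $s$. Let $\ell$ be a prime invertible at $s$. A point $a\in H_s[\ell^k]$ lifts to a section $\tilde a$ of $H[\ell^k]$. The closure of $h(\tilde a_\eta)$ in $H'[\ell^k]$ is quasi-finite and birational over $S$, and it meets the closed fiber since $h_V$ exists. So it is a section. Thus the image of $a$ under $h_V$ is a rational point of $H'_s$ independent of $V$. As these $a$ are dense, the closed fibers of all the $h_V$ have the same graph. Hence $\Gamma\to H$ is finite and birational, and so it is an isomorphism.

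In the last assertion, each $h_V$ is a closed immersion, because over a trait the closure of a generic subtorus is a subtorus (\cite{FC} I.2.9). So the extension is a proper monomorphism.
\end{proof}

\begin{prop}\label{scheme}
\'Etale locally on $S$, $G^*$ is a scheme.
\end{prop}

\begin{proof}
We may assume that $S$ is excellent and strictly local. For separated excellent algebraic spaces, the property that every finite subset lies in an affine open subscheme descends along finite surjections (\cite{Ko} Corollary 48). So we may assume that $S$ is normal, provided that we prove $G^*$ quasi-projective. A smooth group {\it scheme} with connected fibers over a normal local base is quasi-projective (\cite{Ra} V.3.10, V.3.14). It thus suffices to show that $G^*$ is a scheme when $S$ is normal.

The torus parts of $G_\eta$ and $G^*_\eta$ are split, with character groups $\bar X_\eta$ and $\bar Y_\eta$. By Lemma \ref{extend}, they extend to closed split subtori $T_1\subset G$ and $T_2\subset G^*$. The generic fibers of $G/T_1$ and $G^*/T_2$ are dual abelian varieties. Choose isogenies between them in both directions whose composites are multiplication by a positive integer, and extend them by Lemma \ref{extend}. We obtain a separated quasi-finite morphism $G^*/T_2\to G/T_1$. As $G^*\to G^*/T_2$ is affine, it remains to see that $G/T_1$ is a scheme.

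The scheme $G$ has an ample line bundle, by \cite{Ra} again. It is a torsor under a split torus over the normal space $G/T_1$, so $\Pic(G/T_1)\to\Pic(G)$ is surjective. Hence the ample bundle has a $T_1$-linearization. Eigensections of its powers then give a covering of $G$ by $T_1$-stable affine open subsets, and their quotients are affine.
\end{proof}

\section{The dual and the double dual}\label{s:dual}

We first compute the extensions of $Q$ and $G$ that we need (cf.\ \cite{KKN2} Sections 6 and 7).

\begin{lem}\label{ExtQ}
$(1)$ $\cHom(Q,\Gb)=\bar X$ and $\cExt(Q,\Gb)=0$.

$(2)$ $\cHom(Q,\Gmlog)=\cExt(Q,\Gmlog)=0$.

$(3)$ $\cHom(G,\Gb)=\cExt(G,\Gb)=0$.
\end{lem}

\begin{proof}
Let $q$ be the projection from $Q^{\sig_m}$ to the small \'etale site of $S$. We claim that
\begin{equation*}\tag{$*$}
q_*\Gb=\Gb\oplus\bar X,\quad q_*\Gmlog=\Gmlog,\quad R^1q_*\Gb=R^1q_*\Gmlog=0.
\end{equation*}
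By a limit argument, we may assume that $R$ is noetherian and strictly local, that $\cS$ is the characteristic monoid of the closed point, and that $X_\sig=0$. Then $\Spec R_m$ has a $T$-fixed closed point $z$ which lies in every nonempty $T$-stable closed subset. On $[\Spec R_m/T]$ we have $H^0(\Gm)=R^\times$, and $H^1(\Gm)=X$ by the graded Nakayama lemma. The group $H^0(\Gb)$ injects into the stalk at $z$, and so it is $\cS^{\gp}\oplus X$. The connecting map sends the summand $X$ bijectively onto $H^1(\Gm)$. So only $H^1(\Gb)=0$ remains to be proved.

We argue as one does for henselian pairs. Let $J$ be a $T$-equivariant $\Gb$-torsor on $\Spec R_m$. Let $\nu_j\colon W_j\to\Spec R_m$ be the normalizations of the closures of the irreducible components of the log strata, and let $M_j$ be the generic stalk of $\Gb$ on $W_j$. Then $\Gb$ embeds in $\prod_j\nu_{j*}M_j$. Since $H^1(W_j,\Z)=0$, the torsor $J$ also embeds in this product, equivariantly because $T$ is connected. The ring of $W_j$ is graded, and its part of degree $0$ is a domain integral over $R$, hence local. So $W_j$ has exactly one geometric point over $z$. Therefore a germ of $J$ at $z$ extends to an invariant section of the product. The locus where this section belongs to $J$ is open and $T$-stable, and it contains $z$. So $J$ is trivial, and $(*)$ follows.

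As the sheaves in $(*)$ do not depend on $m$, $(*)$ holds for $Q$ too. This is true over every base, and also for $Q\times Q$. Thus a pointed map from $Q$ to $\Gb$ is a section of $\bar X$, and a map from $Q\times Q$ which is trivial on both axes is trivial. An extension of $Q$ by $\Gb$ locally has a pointed section, which is therefore a homomorphism. This proves (1), and (2) follows in the same way.

For (3), note that $\Gb$ on the small site of $G$ is the inverse image of a sheaf on $S$ with torsion-free stalks. Homomorphisms vanish because the fibers of $G$ are connected. An extension is given by a smooth group algebraic space which is \'etale over $G$. The identity components of its fibers form an open subgroup. This subgroup maps to $G$ isomorphically on each fiber, and hence isomorphically.
\end{proof}

\begin{para}\label{delta}
By Lemma \ref{ExtQ}, $\cHom(\tilde A,\Gb)=\bar X$ and $\cExt(\tilde A,\Gb)=0$. Since $A=\tilde A/\bar Y$ and $\bar X\to\cHom(\bar Y,\Gb)$ is injective, we get $\cHom(A,\Gb)=0$ and $\cExt(A,\Gb)=\cHom(\bar Y,\Gb)/\bar X$. Also $\cHom(A,\Gm)=0$ by Proposition \ref{perfect}. Hence $\cHom(A,\Gmlog)=0$, and there is an exact sequence
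$$0\to G^*\to\cExt(A,\Gmlog)\overset\delta\to\cHom(\bar Y,\Gb)/\bar X.$$
Membership in $Q^*$ is tested at points. So $A^*=\delta^{-1}(Q^*/\bar X)$ by \ref{weak} (d).

Consider a section of $Q^*$ over some $U$. To study it locally, we may replace $S$ by $U$, take a suitable chart, and descend to a base of finite type over $\Z$. The section is then a homomorphism $\xi\colon Y\to\cS^{\gp}$ such that
\begin{equation*}\tag{$**$}
N(\xi(y))=0\quad\text{for all $N\in\sig$ and $y\in Y$ with }N(\cdot,y)=0.
\end{equation*}
\end{para}

\begin{prop}\label{surj}
The sequence $0\to G^*\to A^*\to Q^*/\bar X\to0$ is exact.
\end{prop}

\begin{proof}
We have to lift a given $\xi$ as above \'etale locally. Over $\bS$, let $J_\xi$ be the extension of $E$ by $\Gb$ obtained by pushing out $Q$ along $\xi$. Let $\beta$ be the $\Gm$-gerbe of its liftings to a $\Gmlog$-torsor. It is trivial on $Q$.

It is trivial on $E^\Sig$ as well. Indeed, by $(**)$ there is an integer-valued function $\theta$ on the primitive generators of the edges of $\Sig$ such that
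$$\theta((N,l)+y)=\theta(N,l)+N(\xi(y)).$$
Since $\Sig$ is regular, $\theta$ extends to a function which is integral and linear on each cone. This is an equivariant map $Q^\Sig\to\Gb$, that is, a trivialization of the torsor $J_\xi$ on $E^\Sig$. Hence Proposition \ref{GAGF} applies to the pullback of $\beta$ to $A$.

As $J_\xi$ is an extension, $\partial L$ is an ordinary line bundle on $A^2$ for every twisted line bundle $L$. As in Proposition \ref{space}, the lifts of $\xi$ to $A^*$ are the rigidified $L$ with $\partial L$ trivial. Let $\hat R$ be the completion of a strict local ring of $S$. By \ref{weak} (d) and the smoothness of $G^*$, there are compatible lifts over the artinian quotients of $\hat R$. Proposition \ref{GAGF} (2), applied to $A$ and $A^2$, gives a lift over $\hat R$. By Proposition \ref{GAGF} (1) and Artin approximation, there is one over an \'etale neighborhood.
\end{proof}

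\begin{prop}\label{sep}
The zero section of $A^*$ is represented by proper morphisms.
\end{prop}

\begin{proof}
Let $b$ be a section of $A^*$, and let $W_0$ be its zero locus. By Proposition \ref{surj}, $A^*$ is locally of finite presentation. So we may assume that $b\in A^*(S)$, that $S$ is of finite type over $\Z$, and that $\delta(b)$ is the class of a $\xi$ as in \ref{delta}. For $x\in X$, put
$$\kappa_x=\{N\in\sig\mid N\circ\xi=N(x,\cdot)\}.$$
By Lemma \ref{finite} for the transposed pairing, there are only finitely many of these. With their faces they form a fan, since $\{N\mid N(x-x',\cdot)=0\}$ is a face of $\sig$. The zero locus $W$ of $\delta(b)$ is the base change to $S$ of the toric log scheme of this fan, and so it is separated and of finite type. Since $b|_W\in G^*(W)$, $W_0$ is a strict closed subscheme of $W$.

Log modifications are proper and universally surjective, so we may check the properness of $W_0$ after subdividing $\sig$. We may therefore assume that each $\kappa_x$ is a face of $\sig$. Then $W$ is open in $S$, and it suffices to show that $W$ contains the closure of $W_0$. Thus we may assume the following: $S=\Spec V$ for a strictly henselian discrete valuation ring $V$ with fraction field $K$; $\cS$ is the characteristic monoid of the closed point; and $b_K=0$. We must prove that $\kappa_x=\sig$ for some $x$.

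Let $t$ be the splitting of $b_K$. By Lemma \ref{ExtQ} (3), $b|_G$ comes from an extension by $\Gm$, which $t$ splits over $K$. As a rational section of a line bundle on $G$, $t$ has as its divisor a multiple of the closed fiber. This multiple is zero since $t(0)=1$. So $t$ extends to a splitting over $G$. Hence $b$ comes from an extension of $E$ by $\Gmlog$ which splits over $K$. By Lemma \ref{ExtQ} (2), this extension is given by a homomorphism $h\colon\bar Y\to\Gmlog$ with $h_K$ trivial. The induced map $\bar h\colon Y\to\cS^{\gp}$ is $\xi-\langle x,\cdot\rangle$ for some $x$.

Let $F\subset\cS$ be the face of elements which are nonzero in $V$, and let $v\colon F\to\N$ be given by the valuation. The triviality of $h_K$ implies that $\bar h(Y)\subset F^{\gp}$ and $v\circ\bar h=0$. Since $v$ is positive on $F\smallsetminus\{0\}$, it extends to an interior point $N$ of $\sig$. Then $N\in\kappa_x$, and so the face $\kappa_x$ is $\sig$.
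\end{proof}

We come to the first main result.

\begin{thm}\label{main}
Let $A$ be a weak log abelian variety over an fs log scheme $S$.

$(1)$ $A^*$ is a weak log abelian variety. Its semiabelian part is $\cExt(A,\Gm)$, and its pairing is the transpose of that of $A$.

$(2)$ There is a natural isomorphism $A\cong A^{**}$.

\noindent Thus $A\mapsto A^*$ is an anti-equivalence of the category of weak log abelian varieties over $S$ with itself. It preserves the subcategory of log abelian varieties.
\end{thm}

\begin{proof}
The formation of $A^*$ commutes with base change by definition. So \ref{weak} (d) gives (W1), the functoriality, and the last assertion. Propositions \ref{space}, \ref{scheme} and \ref{surj} give (W2). Proposition \ref{sep} and \ref{weak} (c) give (W3).

For (2), we consider the same map as \cite{KKNd} Section 4. Since $\cHom(A,\Gmlog)=0$, there is a canonical morphism $A^*\to R\cHom(A,\Gmlog)[1]$. By adjunction it gives $A\to\cExt(A^*,\Gmlog)$. By \ref{weak} (d), this lands in $A^{**}$, and it is an isomorphism onto $A^{**}$ over each fs log point. Now the stalk of $A/G$ at a geometric point $u$ of an fs log scheme is $(A/G)(u)$, and likewise for $A^{**}/G^{**}$. Hence $G$ maps to $G^{**}$, and $A/G\to A^{**}/G^{**}$ is an isomorphism. Finally $G\to G^{**}$ is a morphism of smooth spaces which is an isomorphism on fibers, and so it is an isomorphism.
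\end{proof}

\begin{rem}\label{r:hom}
In general $A^*$ is not a quotient of $A$. Let $X=Y=\Z^2$ and $\cS^{\gp}=X\otimes Y$, with the tautological pairing. Take for $\sig$ a cone around the identity matrix whose nonzero elements are invertible. The pairing is admissible, and it defines $A=T^{(Y)}_{\log}/Y$ over the log point with chart $\cS$. A homomorphism $A\to A^*$ is given by homomorphisms $a,a'\colon Y\to X$ with $a(y)\otimes y'=a'(y')\otimes y$ for all $y,y'$. Taking $y,y'$ linearly independent, we find $a=a'=0$.
\end{rem}

\section{$D(A)=D(G^*)$}\label{s:FM}

\begin{para}
Let $A$ be a weak log abelian variety over an fs log scheme $S$. Recall that an object of $D(A)$ is a system of quasi-coherent complexes on the fs log schemes over $A$, compatible with derived pullback. The universal extension defines a line bundle $\cL$ on $A\times_SG^*$, the {\it Poincar\'e bundle}. With $p_1,p_2$ the projections, put
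$$\Phi\colon D(G^*)\to D(A),\qquad \Phi(F)=p_{1*}(\cL\otimes p_2^*F).$$
As $G^*$ is flat, quasi-compact and separated over $S$, the functor $\Phi$ preserves colimits and $D^-$, and it commutes with base change.
\end{para}

The second main result is the following.

\begin{thm}\label{FM}
$\Phi$ is an equivalence. It takes convolution on $G^*$ to tensor product, and the structure sheaf of the zero section to $\cO_A$.
\end{thm}

The second sentence follows from the multiplicativity of $\cL$ in $G^*$ and the K\"unneth formula. The first is \'etale local on $S$, and so is the assertion that the restriction $\Phi^-\colon D^-(G^*)\to D^-(A)$ is an equivalence. So we work in the standard situation. We treat $\Phi^-$ in \ref{point}--\ref{general} and unbounded complexes in \ref{unb1}--\ref{unb2}.

\begin{para}\label{point}
Let $R$ be an algebraically closed field. Then $A^\circ=[B/Y]$ for a homomorphism $u\colon Y\to B$, and $G^*$ classifies extensions of $B$ by $\Gm$ together with a lifting of $u$. So the projection $\rho\colon G^*\to B^*$ is affine, and $\rho_*\cO=\bigoplus_yL_{u(y)}$, where $L_b$ is the line bundle on $B^*$ given by $b\in B$. Let $\varpi\colon B\to[B/Y]$ be the projection, and let $\Phi_B\colon D(B^*)\to D(B)$ be Mukai's equivalence \cite{Mu}. We have $\varpi^*\Phi=\Phi_B\rho_*$.

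The functors $\rho_*$ and $\varpi^*$ are exact and conservative, with left adjoints $\rho^*$ and $\varpi_!$. The induced map $\varpi_!\Phi_B\to\Phi\rho^*$ is an isomorphism, because on $B$ it is the sum of the isomorphisms $t_{u(y)}^*\Phi_B(F)\cong\Phi_B(F\otimes L_{u(y)})$, where $t_b$ is the translation by $b$. By adjunction, $\Phi$ is fully faithful on maps with source $\rho^*F$. These objects generate $D(G^*)$ under colimits, and their images generate $D(A)$. So $\Phi$ is an equivalence. So is $\Phi^-$, since $\Phi_B^{-1}$ has bounded amplitude.
\end{para}

\begin{para}\label{free}
Let $R$ be noetherian and $\cS$ free. Since $\Lambda$ is regular, $\cP$ has finite Tor-amplitude over $R$. For a proper morphism $p$ which is almost of finite presentation and of finite Tor-amplitude, $p^*$ has a left adjoint $p_+=p_*(-\otimes\omega_p)$. It commutes with base change and preserves $D^-$ (\cite{SAG} 6.4.5). Apply this to $\cP\times G^*\to G^*$. Then the transform $\Phi_{\cP}\colon D^-(G^*)\to D^-(\cP)$ with kernel $\cL$, which is $\pi^*\Phi^-$, has the left adjoint $\Xi=p_{2+}(\cL^{-1}\otimes p_1^*(-))$. Consider the counit and the unit
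$$\Xi\Phi_{\cP}F\to F\quad(F\in D^-(G^*)),\qquad \pi^*H\to\Phi_{\cP}\Xi\pi^*H\quad(H\in D^-(A)).$$
They are isomorphisms on the derived geometric fibers over $S$, by \ref{point} and Proposition \ref{ff}. Hence they are isomorphisms, since the residue fields generate $D(R)$ as a localizing subcategory (\cite{Ne} Theorem 2.8). As $\pi^*$ is fully faithful, $\Phi^-$ is an equivalence.
\end{para}

\begin{para}\label{general}
Let $j\colon S'=\Spec R'\to S$ be any morphism of affine fs log schemes. By Proposition \ref{bc}, $D^-(A_{S'})$ is the category of $R'$-modules in $D^-(A)$, and the same is true for $G^*$. So if $\Phi^-$ is an equivalence over $S$, it is one over $S'$.

The converse holds if $R\to R'$ has an $R$-linear retraction. In that case every object on either side is a retract of one in the image of $j_*$. Full faithfulness follows by adjunction. Essential surjectivity follows because $D^-(G^*)$ is idempotent complete.

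Now $(N_1,\dots,N_n)$ identifies $\cS$ with $\cS^{\gp}\cap\N^n$. So $\Lambda$ is a direct summand of the $\Lambda$-module $\Z[\N^n]$. Take $R'=R\otimes_\Lambda\Z[\N^n]$ with the chart $\N^n$. Then \ref{free} shows that $\Phi^-$ is an equivalence whenever $R$ is noetherian. By \ref{weak} (a), it is an equivalence for every $R$.
\end{para}

\begin{para}\label{unb1}
We prove that $\Phi$ is fully faithful. We claim that $\Map(H,\Phi F)$ is contractible for $H\in D^{\le-1}(A)$ and $F\in D^{\ge0}(G^*)$.

By adjunction and \'etale descent, this space is a limit of spaces $\Map_{\tilde A_{R'}}(H',M\otimes^L_{R'}\cO)$. Here $\Spec R'$ is \'etale over $G^*\times\bar Y^k$, $H'\in D^{\le-1}$, and $M\in D^{\ge0}(R')$. Now $(\tilde A_{R'})^\circ$ is the colimit of classical stacks which are $G$-torsors over $[\Spec R'_m/T]$. Let $\cO_m$ be their structure sheaves. By convergence of Postnikov towers, the last mapping space is
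$$\varprojlim_a\varprojlim_m\Map\bigl(H',\tau^{[-a,-1]}(M\otimes^L_{R'}\cO_m)\bigr).$$
We saw in the proof of Proposition \ref{bc} that $R'_{cm}\to R'_m$ factors through a free module. So the negative cohomology sheaves of $M\otimes^L\cO_m$ form pro-zero towers. Hence the inner limit is contractible, which proves the claim.

By the claim and \ref{general}, for $F_1\in D^-(G^*)$, $F_2\in D(G^*)$ and large $a$, we have
$$\Map(\Phi F_1,\Phi F_2)=\Map(\Phi F_1,\Phi\tau^{\le a}F_2)=\Map(F_1,\tau^{\le a}F_2)=\Map(F_1,F_2).$$
An arbitrary $F_1$ is a colimit of objects of $D^-(G^*)$, so $\Phi$ is fully faithful.
\end{para}

\begin{para}\label{unb2}
The image of $\Phi$ is thus a localizing subcategory of $D(A)$ which contains $D^-(A)$. Let $H\in D(A)$. We may assume that $A$ comes from a noetherian ring $R_0$. For a prime $\mathfrak p=(f_1,\dots,f_r)$ of $R_0$, let $K_{\mathfrak p}$ be the derived quotient of $R_{0,\mathfrak p}$ by the $f_i$. These Koszul complexes generate $D(R_0)$ as a localizing subcategory (\cite{Ne} Theorem 2.8). So it suffices to show that $H\otimes_{R_0}K_{\mathfrak p}$ is in the image.

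As $K_{\mathfrak p}$ has finite Tor-amplitude, this object is the direct image of the restriction of $H$ to $\cF=A^\circ\times_{R_0}\Spec K_{\mathfrak p}$. This direct image functor preserves colimits and $D^-$. The higher Koszul homology of $(f_1^k,\dots,f_r^k)$ is pro-zero in $k$. So, by \ref{stk} (iii), $R_0\to K_{\mathfrak p}$ factors through an artinian quotient of $R_{0,\mathfrak p}$. By Lemma \ref{nil}, $\cF$ is then the base change of a stack $[B/Y]$ to the truncated ring $R\otimes^L_{R_0}K_{\mathfrak p}$. On this algebraic stack, every complex is the colimit of its truncations $\tau^{\le a}$. This completes the proof of Theorem \ref{FM}.\qed
\end{para}

\begin{cor}
For every weak log abelian variety $f\colon A\to S$, we have $R^if_*\cO_A\cong\bigwedge^i\Lie(G^*)$. In particular, these sheaves are locally free and compatible with base change.
\end{cor}

\begin{proof}
By Theorem \ref{FM}, they are the sheaves $\cExt^i_{\cO_{G^*}}(e_*\cO_S,e_*\cO_S)$. The zero section $e$ is a regular immersion with normal bundle $\Lie(G^*)$.
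\end{proof}

\begin{rem}
One cannot replace $G^*$ by $A^*$ in Theorem \ref{FM}. Over a standard log point with algebraically closed residue field $k$ and with generator $q$ of the log structure, let $A$ be given by $\Z\to\Gmlog\times B$, $1\mapsto(q,b)$, where $b\in B(k)$ has infinite order. Then $H^0(G,\cO)=k[t,t^{-1}]$, while $H^0(G^*,\cO)=\bigoplus_nH^0(B^*,L_{nb})=k$. These rings are the centers of the $k$-linear $\infty$-categories $D(A^*)\simeq D(G)$ and $D(A)\simeq D(G^*)$, which are therefore not equivalent.
\end{rem}

\end{document}
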